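\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb,amsthm,amsmath,amsrefs}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\her}{\mathrm{her}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\D}{\mathcal{D}}

\title{Crossed products of pure C*-algebras by finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the crossed product and the fixed point algebra of a pure C*-algebra by an arbitrary action of a finite group are pure. The action need not be outer or have any Rokhlin-type property, and the algebra need not be simple, unital, separable, exact, or finite. The proof rests on a general position theorem for hereditary subalgebras of pure C*-algebras, and on an approximation of the elements of the crossed product by invertible elements, up to errors of small rank.
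\end{abstract}

\tableofcontents

\section{Introduction}
Pureness is the regularity property of C*-algebras that combines strict comparison with divisibility in the Cuntz semigroup. It was introduced in \cite{Winter}. It holds for all $\mathcal Z$-stable C*-algebras (\cite{Rordam}) and all purely infinite C*-algebras, and also for algebras such as the reduced C*-algebras of nonabelian free groups, which are far from being $\mathcal Z$-stable (\cite{AGKP}, \cite{APTV}). The definition is as follows.

\begin{definition}\label{def: pure}
A C*-algebra $A$ is \emph{pure} if its Cuntz semigroup $\Cu(A)$ is
\begin{itemize}
\item[(i)] \emph{almost unperforated}: $(k+1)x\le ky$ for some $k\in\N$ implies $x\le y$; and
\item[(ii)] \emph{almost divisible}: for all $x'\ll x$ and $k\in \N$ there is $z$ with $kz\le x$ and $x'\le (k+1)z$.
\end{itemize}
\end{definition}

A basic question about a regularity property is whether it survives in crossed products by finite groups. Positive answers have usually required some freeness of the action. For actions with the Rokhlin property the crossed product is locally approximated by matrix algebras over hereditary subalgebras of the original algebra. This was shown in \cite{Osaka-Phillips} in the unital case and in \cite{Santiago} in general, and it is used in the latter paper to show that almost unperforation and pure infiniteness are preserved. For pureness, the most recent results known to us are those of \cite{ABMPS}. They concern actions of compact groups on simple, separable, unital, stably finite C*-algebras, under the assumption of finite Rokhlin dimension with commuting towers or of a version of the tracial Rokhlin property. All these hypotheses supply approximately central elements. A general pure C*-algebra may have no nontrivial central sequences, and a general action may be inner on some subquotients and outer on others, so these methods do not apply.

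Our main result (Theorem \ref{thm: main}) is that for finite groups no hypothesis is needed:
\begin{quote}
\emph{If $A$ is any pure C*-algebra and $\alpha$ is any action of a finite group $G$ on $A$, then $A\rtimes_\alpha G$ and $A^G$ are pure.}
\end{quote}
The same then holds for twisted and partial crossed products, and for crossed products by locally finite groups. For solvable groups we also obtain the converse; we do not prove the converse for other finite groups. Among the other classes considered in \cite{Santiago}, some do require a hypothesis on the action: AF-algebras are not preserved in general (\cite{Blackadar-CAR}), and the corresponding question for the Universal Coefficient Theorem contains the UCT problem (\cite{Barlak-Szabo}), which we do not address.

Two statements take the place of Rokhlin towers. The first (Theorem \ref{thm: position}) says that two hereditary subalgebras of a pure C*-algebra can be made almost orthogonal, relative to a given element, while losing almost nothing of the ideals they generate. For purely infinite algebras this is the main step in the recent proof that pure infiniteness implies strong pure infiniteness (\cite{OpenAI}). We borrow from that paper the use of graphs with freely chosen entries, the use of scaling elements, and the final iteration. The new ingredient is Lemma \ref{lem: avoid}, which works without any infiniteness assumption. The second statement (Proposition \ref{prop: invertible}) says that $A\rtimes_\alpha G$ has stable rank one up to errors of small rank. It is proved by Gaussian elimination, in the spirit of \cite{Rieffel}. It allows us to apply the theory of \cite{APRT} to a quotient of the sequence algebra; quotients of this kind are used for simple algebras in \cite{Fu-Lin}.

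Section 2 collects notation and known results. Section 3 contains the general position theorem. In Section 4 we show that every ideal of $A\rtimes_\alpha G$ is built from at most $|G|$ direct summands of crossed products of subquotients of $A$, and that full elements of $A\rtimes_\alpha G$ dominate almost full elements of $A$. Section 5 is devoted to the approximation by invertible elements. The main theorem and its consequences are in Section 6.

\section{Preliminary definitions and results}

Ideals are closed and two-sided, and $\widetilde A$ is obtained by adjoining a new unit to $A$. For $a\in A_+$ we put $\her(a)=\overline{aAa}$. For positive contractions, $a\prec b$ means $ba=a$. The support projection in $A^{**}$ of a hereditary subalgebra $D$ is denoted by $p_D$.

\subsection{The Cuntz semigroup}
We refer to \cite{APT} for the basic theory. For $s\in A$ we write $[s]=[s^*s]=[ss^*]$, so that $[s+t]\le [s]+[t]$ and $[st]\le [s],[t]$. Two standard facts will be used without comment. If $a$ is self-adjoint, $b\ge 0$, and $a\le b$, then $a_+\precsim b$. If $a\precsim b$ and $\epsilon>0$, then there is $y$ with
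\[
y^*y=(a-\epsilon)_+,\qquad yy^*\in\her(b),
\]
and the partial isometry in the polar decomposition of $y$ implements an isomorphism $\her(y^*y)\cong\her(yy^*)$.

A \emph{functional} is an additive, order-preserving map $\lambda\colon \Cu(A)\to[0,\infty]$ that preserves $0$ and suprema of increasing sequences. The \emph{rank} of $x$ is the function $\widehat x(\lambda)=\lambda(x)$. We write $x<_s y$ if $(k+1)x\le ky$ for some $k$. An element of $\Cu(A)$ is \emph{full} if it generates $A$ as an ideal. If $y$ is full and $x'\ll x$, then $x'$ is below a multiple of $y$.

Let $A$ be separable and let $J$ be an ideal. Then $\Cu(J)$ is an ideal of $\Cu(A)$ with a largest element $\omega_J$, and $x\le y$ holds in $\Cu(A/J)$ if and only if $x\le y+\omega_J$ (\cite{CRS}). For $x=[a]$ we denote by $x_J$ the class of a strictly positive element of $\her(a)\cap (J\otimes\K)$. This is the largest element of $\Cu(J)$ below $x$, and the map $x\mapsto x_J$ is additive and order-preserving. It sends full elements to full elements of $\Cu(J)$.

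\begin{lemma}\label{lem: Cu}
Let $A$ be a C*-algebra. In (iv) and (v) assume that $A$ is separable and $J$ is an ideal.
\begin{itemize}
\item[(i)] If $x'\ll x\le y$, then there is $c$ with $x'+c\le y\le x+c$.
\item[(ii)] If $x'\ll x$ and $2x\le y$, then there is $c$ with $x'+c\le y\le 2c$.
\item[(iii)] If $x'\ll x$ and $\widehat x\le\gamma\widehat y$ with $0<\gamma<1$, then $x'<_s y$. In particular $jx'\le jy$ for some $j\ge1$, and $x\le y$ if $A$ is pure.
\item[(iv)] If $x'\ll x\le y+\omega_J$, then $x'\le y+t$ for some $t\ll x_J$.
\item[(v)] Let $y\in\Cu(A)$ have image $\bar y$ in $\Cu(A/J)$. If $z'\ll z$ and $kz\le \bar y$ in $\Cu(A/J)$, then there is $z_0\in \Cu(A)$ with $kz_0\le y$ whose image dominates $z'$.
\end{itemize}
\end{lemma}
\begin{proof}
By \cite[Proposition 4.6]{APT}, if $x'\ll x$, $w'\ll w$, and $x+w\le y$, then there is $c$ with $x'+c\le y\le x+c$ and $w'\le c$. This gives (i). For (ii), choose $x'\ll x''\ll x$ and apply it to the pairs $x'\ll x''$ and $x''\ll x$. Part (iii) follows from \cite[Proposition 2.2.6]{Robert}, and (iv) from the almost Riesz decomposition property \cite[Proposition 5.1.1]{Robert}. Part (v) follows from the projectivity of the cone over $\M_k$ (\cite{Loring}).
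\end{proof}

\subsection{Pure C*-algebras}
Pureness is invariant under Morita equivalence, and it passes to hereditary subalgebras, quotients, inductive limits, and extensions (see \cite{PTV}). We use the following two theorems.

\begin{theorem}(\cite[Theorem 5.7]{APTV})\label{thm: APTV}
Let $A$ be a C*-algebra and let $m,C\in\N$. Suppose that in $\Cu(A)$:
\begin{itemize}
\item[(i)] $x<_s y_i$ for $i=1,\dots,m$ implies $x\le y_1+\dots+y_m$;
\item[(ii)] for all $y'\ll y$ and $k\ge1$ there is $z$ with $kz\le y$ and $y'\le Ckz$.
\end{itemize}
Then $A$ is pure.
\end{theorem}

A C*-algebra is \emph{nowhere scattered} if it has no nonzero elementary subquotient; equivalently, if no irreducible representation contains a rank one projection in its range.

\begin{theorem}(\cite[Theorems 3.8 and 7.13]{APRT})\label{thm: APRT}
Let $A$ be a separable C*-algebra of stable rank one.
\begin{itemize}
\item[(i)] Any two elements of $\Cu(A)$ have an infimum, and $(x\wedge y)+z=(x+z)\wedge(y+z)$.
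\item[(ii)] If $A$ is nowhere scattered, then for all $x\in \Cu(A)$ and $k\ge1$ there is $z$ with $k\widehat z=\widehat x$.
\end{itemize}
\end{theorem}

Let $\widehat A$ be the spectrum of $A$. For an element, a Cuntz class, or a subalgebra $X$, let $\supp(X)$ be the open set of those $\pi\in\widehat A$ that do not annihilate $X$. Recall that $\pi\mapsto\|\pi(a)\|$ is lower semicontinuous, and that $\{\pi:\|\pi(a)\|\ge\delta\}$ is compact for $\delta>0$ (\cite[Section 3.3]{Dixmier}). Compact sets are not assumed to be Hausdorff.

\begin{lemma}\label{lem: divide}
Let $A$ be pure, let $D$ be a hereditary subalgebra, and let $K\subseteq\supp(D)$ be compact.
\begin{itemize}
\item[(i)] There are chains $a_0\prec a_1\prec\dots\prec a_l$ of positive contractions in $D$, of any length, with $\|\pi(a_0)\|=1$ for $\pi\in K$.
\item[(ii)] For every $l$ there are a hereditary subalgebra $D_0\subseteq D$ with $K\subseteq\supp(D_0)$ and partial isometries $v_0,\dots,v_l\in A^{**}$ such that $v_0=p_{D_0}$, $v_i^*v_j=\delta_{i,j}p_{D_0}$, and $v_iD_0\subseteq D$. In particular, there is a contraction $z\in D$ with $z^2=0$ and $\|\pi(z)\|=1$ for $\pi\in K$.
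\item[(iii)] If $D'$ is another hereditary subalgebra with $K\subseteq\supp(D')$, then there is a contraction $S$ with $S^*S\in D$, $SS^*\in D'$, and $\|\pi(S)\|=1$ for $\pi\in K$.
\end{itemize}
\end{lemma}
\begin{proof}
By compactness there are $a\in D_+$ and $\delta>0$ with $\|\pi(a)\|>\delta$ on $K$, and (i) follows by functional calculus.

For (ii), choose $d$ with $(l+1)[d]\le[a_1]$ and $[a_0]\le(l+2)[d]$. Then $K\subseteq\supp((d-\epsilon)_+)$ for some $\epsilon>0$, and $\her((d-\epsilon)_+)\otimes \M_{l+1}$ is carried by a partial isometry onto a hereditary subalgebra of $D$. Let $D_0$ be its first corner. For $z$ take $v_1a$, with $a\in D_0$ as in (i).

For (iii), take $a_0\prec a_1\prec a_2$ as in (i) in the intersection of the ideals generated by $D$ and $D'$. Then $[a_1]\le k[b]$ and $[a_1]\le k[b']$ for some $k$, $b\in D_+$, and $b'\in D'_+$. Choose $d$ with $(k+1)[d]\le[a_1]$ and $[a_0]\le(k+2)[d]$. Then $d\precsim b$ and $d\precsim b'$. Choose $\epsilon$ as before and write $(d-\epsilon)_+=y^*y=y'^*y'$, with $yy^*\in D$ and $y'y'^*\in D'$. The element $y'y^*$ is nonzero at every point of $K$, and it remains to normalize it by functional calculus.
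\end{proof}

\begin{lemma}\label{lem: product}
If $A$ is pure, then $\ell_\infty(\N,A)$ is nowhere scattered, and hence so is $A$.
\end{lemma}
\begin{proof}
Suppose that $\pi(a)$ is a rank one projection, where $\pi$ is irreducible and $a=(a_m)_m$ is a positive contraction. By almost divisibility with $k=2$ there are contractions $z_m\in\her((a_m-\frac14)_+)$ and $d_m\prec z_m^*z_m$ such that $z_m^2=0$ and $[(a_m-\frac12)_+]\le3[d_m]$. Hence
\[
(a_m-\tfrac34)_+=\sum_{i=1}^3y_{m,i}^*y_{m,i}=\sum_{i=1}^3y_{m,i}^*z_m^*z_my_{m,i}
\]
for some contractions $y_{m,i}\in\overline{d_mA}$. Thus $\pi(z)\ne0$, where $z=(z_m)_m$. But $z\in\her(a)$, so $\pi(z)$ is a multiple of $\pi(a)$. This contradicts $z^2=0$.
\end{proof}

\subsection{Crossed products}
From now on $G$ is a finite group of order $n$, $\alpha\colon G\to\Aut(A)$ is an action, and $B=A\rtimes_\alpha G$. Let $u_g$ be the canonical unitary multipliers, and let $E(\sum_g a_gu_g)=a_e$. The inequality $|\sum_g x_g|^2\le n\sum_g|x_g|^2$ gives
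\begin{equation}\label{eq: PP}
b\le nE(b),\qquad b\in B_+.
\end{equation}
The inclusion $A\subseteq B$ and the regular representation $B\to\M_n(A)$ induce maps
\[
\iota\colon\Cu(A)\to\Cu(B),\qquad \rho\colon\Cu(B)\to\Cu(A),
\]
which preserve $\ll$. Put $N=\rho\circ\iota$. Then
\begin{equation}\label{eq: iota-rho}
N(w)=\sum_{g\in G}\alpha_g(w),\qquad \iota(N(w))=n\,\iota(w),\qquad x\le\iota(\rho(x)).
\end{equation}
The last inequality follows from \eqref{eq: PP}, since $E(b)$ is a diagonal entry of the image of $b$ in $\M_n(A)$.

\section{General position in pure C*-algebras}
No group appears in this section. We first show that a pair of elements of a pure C*-algebra can be avoided, in all irreducible representations at once, by contractions taken from a prescribed hereditary subalgebra.

\begin{lemma}\label{lem: avoid}
Let $A$ be pure, let $D$ be a hereditary subalgebra, let $K\subseteq\supp(D)$ be compact, and let $T_1,T_2\in A$. Then there are contractions $S_1,S_2\in D$ such that
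\[
\max\big(\|\pi(S_1-T_1)\|,\|\pi(S_2-T_2)\|\big)\ge\tfrac15,\qquad \pi\in K.
\]
\end{lemma}
\begin{proof}
Take $D_0$, $v_0$, and $v_1$ as in Lemma \ref{lem: divide}(ii), and write $d^\sharp=v_1dv_1^*$ for $d\in D_0$. Choose $e_0\prec e_1\prec e_2\prec e_3$ in $D_0$ with $K\subseteq\supp(e_0)$. Put
\[
b=e_3+e_3^\sharp,\qquad h=b\big(\tfrac14-T_1e_1^2T_1^*\big)b,\qquad c=bh_+b\in D.
\]
In any representation, a vector $\xi=b\zeta$ with $\zeta$ in the range of $h_+$ satisfies $\|e_1T_1^*\xi\|\le\frac12\|\xi\|$. Therefore
\begin{equation}\label{eq: c}
\|p_{\her(c)}T_1e_1\|\le\tfrac12.
\end{equation}
Let $I$ be the ideal generated by $c$. It contains $h_+$, because $h_+\in\her(b)$.

We first work in $A/I$, and omit the quotient map. There $\frac14b^2\le bT_1e_1^2T_1^*b$, so $b\precsim e_1$. Since $e_2+e_2^\sharp\prec b$, there is $x\in\her(b)$ with $x^*x=e_2+e_2^\sharp$ and $xx^*\in\her(e_1)$. Then $(x^*x)x=x$, and so, as in \cite{Blackadar-Cuntz},
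\[
V=x+(1-x^*x)^{1/2}
\]
is an isometry. The projection $p=1-VV^*$ lies in $\her(b)$. We have $V^*e_0^\sharp=0$, so $pe_0^\sharp=e_0^\sharp$. Thus $\pi(p)\neq0$ for every $\pi\in K$ that vanishes on $I$.

Put $T=pT_2p$. By Lemma \ref{lem: divide}(ii) there is a contraction $z\in\her((TT^*-\frac14)_+)$ with $z^2=0$, and with $\|\pi(z)\|=1$ whenever $\|\pi(T)\|\ge\frac34$. Put $S=p-z^*z$. Let $\pi$ be an irreducible representation of $A/I$ with $\pi(p)\ne0$. Then $\|\pi(S)\|=1$, because either $\pi(S)=\pi(p)$, or $\pi(S)$ fixes the nonzero range of $\pi(z)$. We claim that $\|\pi(S-T)\|\ge\frac14$. Otherwise $\|\pi(T)\|>\frac34$, and hence $\|\pi(z)\|=1$. So there are unit vectors $\xi$ in the range of $\pi(z^*z)$ with $\|\pi(S)\xi\|$ arbitrarily small. These vectors satisfy $\|\pi(T^*)\xi\|\ge\frac12$, which is a contradiction.

Lift $S$ to a contraction $S_2\in D$. By the claim, the set
\[
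K'=\{\pi\in K:\|\pi(S_2-T_2)\|\le\tfrac15\}
\]
is contained in $\supp(c)$. It is closed in $K$, hence compact. By Lemma \ref{lem: divide}(iii) there is a contraction $S_1$ with $S_1^*S_1\in\her(e_0)$, $S_1S_1^*\in\her(c)$, and $\|\pi(S_1)\|=1$ on $K'$. Then $S_1\in D$ and $p_{\her(c)}S_1e_1=S_1$. By \eqref{eq: c} we get $\|\pi(S_1-T_1)\|\ge\frac12$ for $\pi\in K'$.
\end{proof}

\begin{theorem}\label{thm: position}
Let $A$ be a pure C*-algebra, let $t\in A$, and let $\epsilon>0$. For $i=1,2$ let $D_i$ be a hereditary subalgebra and let $K_i\subseteq\supp(D_i)$ be compact. Then there are hereditary subalgebras $D_i'\subseteq D_i$ such that $K_i\subseteq\supp(D_i')$ and
\[
\|p_{D_2'}\,t\,p_{D_1'}\|\le\epsilon.
\]
\end{theorem}
\begin{proof}
Put $\gamma=\frac1{40}$ and $\theta=(1-\gamma^2)^{1/2}$. It is enough to obtain the bound $\theta$ when $\|t\|\le1$. Indeed, by Lemma \ref{lem: divide}(i) we may shrink $D_i$ so that a positive contraction $f_i$ of the original $D_i$ acts on it as a unit. Replacing $t$ by $f_2tf_1$ and rescaling, we then see that $\|p_{D_2}tp_{D_1}\|$ can be reduced by the factor $\theta$, and this can be repeated.

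So let $\|t\|\le1$. Choose a positive contraction $a\in D_1$ with $\|\pi(a)\|=1$ on $K_1$. Apply Lemma \ref{lem: divide}(ii) to $D_2$ to get $D_0$ and $v_0,\dots,v_3$. Choose $f\prec f'\prec q\prec q'$ in $D_0$ with $K_2\subseteq\supp(f)$. Let $k(s)=\min(2,1/s)$, and for $i=1,2$ define the following elements of $A$:
\[
Y_0=2qta,\qquad Y_i=2q'v_i^*ta,\qquad X=Y_0Y_0^*,\qquad T_i=Y_iY_0^*k(X).
\]
Note that $\|Y_0^*k(X)\|\le\sqrt2$. Apply Lemma \ref{lem: avoid} to $T_1$, $T_2$, the subalgebra $\her((X-\frac12)_+)$, and the compact set $\{\pi:\|\pi(X)\|\ge\frac34\}$. The resulting contractions satisfy $q'S_i=S_i$ and $S_iXk(X)=S_i$. Put
\[
L=\tfrac12\Big(v_0+v_1S_1+v_2S_2+v_3(3-S_1^*S_1-S_2^*S_2)^{1/2}\Big).
\]
Then $L^*L=p_{D_0}$ and $LD_0\subseteq D_2$. Let $D_2'=\her(LfL^*)$ and $P=Lf'L^*$. We have $K_2\subseteq\supp(D_2')$ and $p_{D_2'}\le P\le1$. Put
\[
h=a(1-t^*Pt)a=a(1-t^*t)a+at^*(1-P)ta.
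\]

We claim that $\|\pi(h)\|>\gamma^2$ for $\pi\in K_1$. Suppose that this fails for some $\pi$, and take all norms in this representation. Then $\|(1-P)ta\|\le\gamma$ and $\|ta\|\ge1-\gamma$. Let $y=f'L^*ta$. Then $Ly=Pta$, so $\|ta-Ly\|\le\gamma$ and $\|y\|\ge1-2\gamma$. Since $2qLy=y$ and $2q'v_i^*Ly=S_iy$, we get
\[
\|Y_0-y\|\le2\gamma,\qquad\|Y_i-S_iy\|\le2\gamma.
\]
Hence $\|X\|\ge(1-4\gamma)^2>\frac34$, and for $i=1,2$,
\[
\|T_i-S_i\|=\|(Y_i-S_iY_0)Y_0^*k(X)\|\le4\sqrt2\,\gamma<\tfrac15.
\]
This contradicts the choice of $S_1$ and $S_2$, and proves the claim.

Let $D_1'=\her(a(h-\gamma^2)_+a)$. By the claim, $K_1\subseteq\supp(D_1')$. In any representation, if $\zeta$ is in the range of $(h-\gamma^2)_+$ and $\xi=a\zeta$, then
\[
\langle(1-t^*Pt)\xi,\xi\rangle=\langle h\zeta,\zeta\rangle\ge\gamma^2\|\zeta\|^2\ge\gamma^2\|\xi\|^2.
\]
Such vectors $\xi$ are dense in the range of $p_{D_1'}$. Therefore $\|p_{D_2'}tp_{D_1'}\|^2\le1-\gamma^2$.
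\end{proof}

\section{Ideals and full elements of $A\rtimes_\alpha G$}
For an action with the Rokhlin property every ideal of $B$ comes from an invariant ideal of $A$. The next proposition is the substitute for general actions. It holds for every C*-algebra $A$.

\begin{proposition}\label{prop: strata}
Let $J$ be an ideal of $B$. There are $G$-invariant ideals $0=I_0\subseteq I_1\subseteq\dots\subseteq I_n$ of $A$ such that the ideals $J_k=J\cap(I_k\rtimes_\alpha G)$ satisfy:
\begin{itemize}
\item[(i)] $J_n=J$;
\item[(ii)] $J_k/J_{k-1}$ is a direct summand of $(I_k/I_{k-1})\rtimes_\alpha G$, for $1\le k\le n$.
\end{itemize}
\end{proposition}
\begin{proof}
For $\sigma\in\widehat A$ put
\[
d(\sigma)=\sup\{\|\sigma(E(x))\|:x\in J_+,\ \|x\|<1\}.
\]
This function is lower semicontinuous, $G$-invariant, and bounded by $1$. Let $I_k$ be the ideal with support $\{\sigma:d(\sigma)>1-k/n\}$. Then $E(J)\subseteq I_n$, which gives (i).

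Fix $k$ and put $c=1-k/n\ge0$. Cutting down by an approximate unit of $I_k$, and lifting positive elements, we see that the function associated with $J_k/J_{k-1}$ is the restriction of $d$ to the spectrum of $I_k/I_{k-1}$. So to prove (ii) we may assume that $c<d\le c+1/n$ everywhere, and we must show that $J+J^\perp=B$, where $J^\perp$ is the annihilator of $J$.

Let $x\in J_+$ with $\|x\|<1$. Choose an approximate unit $(e_i)_i$ of $J$ with $x\le e_i$ and $\|e_i\|<1$. By \eqref{eq: PP},
\[
e_i-x\le n\big(E(e_i)-E(x)\big)\le nc+1-nE(x).
\]
In an irreducible representation $\pi$ of $B$ that does not vanish on $J$ we have $\pi(e_i)\to1$ strongly, and therefore
\[
\|\pi((nE(x)-x)_+)\|\le nc.
\]
The kernels of these representations intersect in $J^\perp$, so the same estimate holds for every $\pi$ that vanishes on $J^\perp$. Suppose that some irreducible $\pi$ vanishes on $J+J^\perp$. Then $\|\pi(E(x))\|\le c$ for all $x$ as above. Choose $\sigma\in\widehat A$ whose kernel contains that of $\pi|_A$. Then $d(\sigma)\le c$, a contradiction.
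\end{proof}

\begin{corollary}\label{cor: scattered}
If $A$ is nowhere scattered, then so is $B$.
\end{corollary}
\begin{proof}
Let $\pi$ be an irreducible representation of $B$ whose range contains the compact operators, and let $J$ be their preimage. Let $k$ be minimal with $\pi(I_k\rtimes_\alpha G)\neq0$. The resulting irreducible representation of $(I_k/I_{k-1})\rtimes_\alpha G$ is nonzero on the summand $J_k/J_{k-1}$, so it vanishes on the complementary summand. Thus $\pi(I_k)$ is a nonzero algebra of compact operators, and $A$ has an elementary subquotient.
\end{proof}

\begin{lemma}\label{lem: local}
Let $A$ be pure, let $b\in B_+$ be full, and let $\sigma\in\widehat A$. Then there is $a\in A_+$ with $\sigma(a)\ne0$ and $a\precsim b$ in $B$.
\end{lemma}
\begin{proof}
Let $\varphi$ be a vector state of $\sigma$, and let $p\in A^{**}$ be its support, a minimal projection. The algebra
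\[
pB^{**}p=\bigoplus_{g\in G}pA^{**}\alpha_g(p)u_g
\]
is finite dimensional. Hence there are finitely many inequivalent irreducible representations $\pi_i$ of $B$ such that each $\pi_i(p)$ has finite rank and $\bigoplus_i\pi_i$ is faithful on $pB^{**}p$. Each $\pi_i(b)$ is nonzero, and so it has infinite rank by Lemma \ref{lem: product} and Corollary \ref{cor: scattered}. By Kadison's transitivity theorem there is $x\in B$ such that, for all $i$, $\pi_i(b^{1/2}x)$ is isometric on the range of $\pi_i(p)$. Then $px^*bxp=p$, and so $\psi(x^*bx)=1$ for every state $\psi$ of $\widetilde B$ that extends $\varphi$.

Let $\mathcal C=\{h\in\widetilde A_+:\varphi(h)=0\}$. Since $\varphi$ is pure, a state of $\widetilde B$ that vanishes on the cone $\mathcal C$ extends $\varphi$. The set of states $\psi$ with $\psi(x^*bx)\le\frac12$ is compact, so there is a single $h\in\mathcal C$ with $\psi(h)\ge1$ for all of them. This set contains the character of $\widetilde B$ that vanishes on $B$, so $a=(\frac12-h)_+$ belongs to $A$. We have $\frac12-h\le x^*bx$, whence $a\precsim b$. Finally, $\varphi(a)=\frac12$.
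\end{proof}

\begin{proposition}\label{prop: sub}
Let $A$ be pure, let $b\in B_+$ be full, and let $K\subseteq\widehat A$ be compact. Then there is $w\in\Cu(A)$ with $K\subseteq\supp(w)$ and $\iota(w)\le[b]$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem: local} and compactness there are $a_1,\dots,a_m\in A_+$ and $\delta>0$ such that $a_i\precsim b$ and the compact sets $K_i=\{\sigma:\|\sigma(a_i)\|\ge2\delta\}$ cover $K$. Let $D_i=\her((a_i-\delta)_+)\subseteq A$. Choose $T_i\in B$ such that $T_iT_i^*\in\her(b)$ and $T_i^*T_i$ acts as a unit on $D_i$. For $i\ne j$ write $T_j^*T_i=\sum_gt_{j,i,g}u_g$, so that
\[
p_{D_j}T_j^*T_i\,p_{D_i}=\sum_{g\in G}p_{D_j}\,t_{j,i,g}\,p_{\alpha_g(D_i)}\,u_g.
\]
Apply Theorem \ref{thm: position} to $t_{j,i,g}$, $\alpha_g(D_i)$, and $D_j$, for each triple $(j,i,g)$ in turn. Later applications only shrink the subalgebras, and so they preserve earlier estimates. We may thus assume that $\|p_{D_j}T_j^*T_ip_{D_i}\|\le1/(2m)$ for $i\ne j$, while still $K_i\subseteq\supp(D_i)$.

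Choose positive $d_i\in D_i$ with $K_i\subseteq\supp(d_i)$. The row $R=(T_1d_1,\dots,T_md_m)$ satisfies
\[
RR^*\in\her(b),\qquad R^*R\ge\tfrac12\,\mathrm{diag}(d_1^2,\dots,d_m^2).
\]
So $w=[d_1]+\dots+[d_m]$ is as required.
\end{proof}

\section{Approximation by invertible elements}
Throughout this section $A$ is separable and pure, and it has the form $A_0\otimes\K$ with $G$ acting trivially on $\K$. We fix a full element $u\in\Cu(A)$.

An element $s\in B$, or its class $[s]$, is called \emph{$k$-small} if $k\rho([s])\le u$. By \eqref{eq: iota-rho}, a $k$-small class is below $\iota(u)$. Adjoints and multiples of $k$-small elements are $k$-small. By almost unperforation, the sum of two $3k$-small elements is $k$-small.

For $v\in\Cu(A)$, let $\D(v)\subseteq\widetilde B$ be the closure of
\[
\{g+s: g\in\widetilde B\text{ invertible},\ s\in B,\ [s]\le\iota(v)\}.
\]
This set is invariant under left and right multiplication by invertible elements.

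\begin{lemma}\label{lem: eliminate}
Let $v,w,w_0\in\Cu(A)$. Suppose that $N(w)+2w\le v$, and that $N(w)$ is below a multiple of $w_0$. Then $\D(v+w)\subseteq\D(v+w_0)$.
\end{lemma}
\begin{proof}
It suffices to show that $1+s\in\D(v+w_0)$ whenever $[s]\le\iota(v+w)$, and we are free to make small perturbations. We may assume that $s=ese$, where $e=1\otimes e'$ for a finite rank projection $e'\in\K$. Choose three orthogonal projections of infinite rank that are orthogonal to $e'$, and let $e_v,e_w,e_0$ be the corresponding multipliers of $A$. Choose $a_v,a_w,a_0\in A_+$ in the respective corners, representing $v,w,w_0$, and put $a=a_v+a_w$.

Since $s^*s\precsim a$, after a perturbation we have $s=pq$ with $p\in\overline{eBa}$ and $q\in\overline{aBe}$. As $p^2=q^2=0$,
\[
(1+p)(1+pq)(1-q)=1+p-q=(1-q)(1+qp)(1+p).
\]
So we may replace $s$ by $qp$, and assume that $s\in\overline{aBa}$. Write $s=s_{vv}+s_{vw}+s_{wv}+s_{ww}$, where $s_{vw}=e_vse_w$, and so on. After another perturbation, $s_{ww}=s'(a_w-\delta)_+$ for some $s'\in e_wBe_w$ and $\delta>0$.

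We now perturb $s_{vw}$. Write $s_{vw}=\sum_gr_gu_g$, with $r_g\in\overline{a_vA\alpha_g(a_w)}$. Then
\[
d=E(s_{vw}s_{vw}^*)=\sum_gr_gr_g^*
\]
lies in $\her(a_v)$ and satisfies $[d]\le N(w)$. Fix $\eta>0$. Let $h=f(d)$, where $f$ is $0$ on $[0,\eta]$, linear on $[\eta,2\eta]$, and $1$ on $[2\eta,\infty)$. By \eqref{eq: PP} we have $\|s_{vw}-hs_{vw}\|^2\le2n\eta$. The element $c=(\eta-d)_+a_v(\eta-d)_+$ of $\her(a_v)$ is orthogonal to $h$. Since $(\eta-d)_+^2+d$ is invertible in $\widetilde A$,
\[
N(w)+2w\le v\le[c]+[d]\le[c]+N(w).
\]
Let $\lambda$ be a functional on $\Cu(A)$. If $\lambda(N(w))<\infty$, then $2\lambda(w)\le\lambda([c])$. Otherwise $\lambda(w_0)=\infty$. Hence $w\le[c]+w_0$ by Lemma \ref{lem: Cu}(iii). Choose $x\in A$ with $x^*x=(a_w-\delta)_+$ and $xx^*\in\her(c+a_0)$, and put
\[
r=hs_{vw}+\eta x\in\overline{(a_v+a_0)Ba_w}.
\]
Then $x^*r=\eta(a_w-\delta)_+$, and $r\to s_{vw}$ as $\eta\to0$.

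It remains to show that $t=1+s_{vv}+r+s_{wv}+s_{ww}$ belongs to $\D(v+w_0)$. Put $l=-\eta^{-1}s'x^*$ and $m=s_{wv}+l+ls_{vv}$. Both lie in $e_wB(e_v+e_0)$, and $lr=-s_{ww}$. Row and column operations give
\[
(1-r)(1+l)\,t\,(1-m)=1+(s_{vv}-rm).
\]
The elements $r$, $l$, and $m$ have square zero, so the factors multiplying $t$ are invertible. Finally, $s_{vv}-rm\in\overline{(a_v+a_0)B}$, so its class is below $\iota(v+w_0)$.
\end{proof}

\begin{proposition}\label{prop: invertible}
For every $k$, each element of $1+B$ is a limit of elements $g+s$, with $g\in\widetilde B$ invertible and $s\in B$ a $k$-small element.
\end{proposition}
\begin{proof}
Since $A$ contains an approximate unit of $B$, it suffices to treat $1+b$ with $[b]\le\iota(W)$, where $W\ll W_1\ll W_2\ll W_3$ in $\Cu(A)$. Choose $C$ with $4nN(W_2)\le Cu$, and put $L=(C+1)k$. By almost divisibility there are $w\ll w_1$ and $w_0$ such that
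\[
Lw_1\le W_2,\qquad W\le(L+1)w,\qquad (L+1)w_0\le N(w_1),\qquad N(w)\le(L+2)w_0.
\]
Let $v=N(w)+2w$. Applying Lemma \ref{lem: eliminate} $L+1$ times we get
\[
1+b\in\D(v+(L+1)w)\subseteq\D(v+(L+1)w_0)\subseteq\D(4N(w_1)).
\]
If $[s]\le\iota(4N(w_1))$, then $\rho([s])\le4nN(w_1)$, and so $(C+1)k\rho([s])\le4nN(W_2)\le Cu$. By almost unperforation, $s$ is $k$-small.
\end{proof}

Call $(b_m)_m\in\ell_\infty(\N,B)$ \emph{negligible} if, for every $k$, the distance from $b_m$ to the set of $k$-small elements tends to $0$. The negligible sequences form an ideal. Let $Q$ be the quotient of $\ell_\infty(\N,B)$ by this ideal. (It may be zero.)

\begin{lemma}\label{lem: Q}
There is a separable, nowhere scattered subalgebra $Q_0\subseteq Q$ of stable rank one that contains the image of the constant sequences.
\end{lemma}
\begin{proof}
Stable rank one and nowhere scatteredness are separably inheritable (\cite[II.8.5]{Blackadar-book}, \cite[Section 4]{Thiel-Vilalta}), so it suffices to prove them for $Q$. Since $\ell_\infty(\N,B)=\ell_\infty(\N,A)\rtimes G$, the algebra $Q$ is nowhere scattered by Lemma \ref{lem: product} and Corollary \ref{cor: scattered}.

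Let $(t_m)_m$ be a bounded sequence in $1+B$, and let $M=1+\sup_m\|t_m\|$. Choose invertible elements $g_m$ and $3m$-small elements $s_m$ with $\|t_m-g_m-s_m\|<1/m$. We may take $g_m\in1+B$. Then $g_m^*g_m\le2M^2+2s_m^*s_m$, so $(|g_m|-\sqrt2M)_+$ is $3m$-small. Write $g_m=v_m|g_m|$ with $v_m\in1+B$ unitary, and put $h_m=\min(|g_m|,\sqrt2M)$. Then $(t_m-v_mh_m)_m$ is bounded and negligible. For every $\epsilon>0$ the sequence $(v_m(h_m+\epsilon))_m$ is invertible in the unitization of $\ell_\infty(\N,B)$. Thus every element of $1+Q$ is a limit of invertible elements, and $Q$ has stable rank one.
\end{proof}

For $x\in\Cu(B)$ we write $\bar x$ for its image in $\Cu(Q_0)$.

\begin{lemma}\label{lem: lift}
Let $x'\ll x$ and $y_1,y_2$ be in $\Cu(B)$, let $z'\ll z$ in $\Cu(Q_0)$, and let $p,q,k\in\N$. Suppose that $\bar x\le\bar y_1+pz'$ and $qz\le\bar y_2$. Then there are $z_0,r\in\Cu(B)$ such that $r$ is $k$-small and
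\[
x'\le y_1+pz_0+r,\qquad qz_0\le y_2+r.
\]
\end{lemma}
\begin{proof}
Since $B$ is stable, we may identify matrices over $B$ or $Q$ with elements of $B$ or $Q$. Let $a,b_1,b_2\in B_+$ represent $x,y_1,y_2$. Choose $c\in Q_+$ and $\epsilon>0$ such that $x'\le[(a-\epsilon)_+]$, and such that $z'\le[(c-\epsilon)_+]$ and $[c]\le z$ in $\Cu(Q)$. Lift $c$ to a positive sequence $(c_m)_m$.

Suppose that $(f_m)_m$ and $(f_m')_m$ are positive sequences with $(f_m)_m\precsim(f_m')_m$ in $Q$. Then for all large $m$ there are $d_m\in B$ and a self-adjoint $3k$-small element $s_m$ with $\|f_m-d_m^*f_m'd_m-s_m\|<\epsilon$. Hence $[(f_m-\epsilon)_+]\le[f_m']+[s_m]$. Apply this to
\[
a\precsim b_1\oplus\big((c-\epsilon)_+\otimes1_p\big),\qquad c\otimes1_q\precsim b_2.
\]
For large $m$, take $z_0=[(c_m-\epsilon)_+]$ and let $r$ be the sum of the two error terms.
\end{proof}

\begin{proposition}\label{prop: error}
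Let $x,y\in\Cu(B)$.
\begin{itemize}
\item[(i)] If $jx\le jy$ for some $j\ge1$, then $x\le y+\iota(u)$.
\item[(ii)] For all $y'\ll y$ and $k\ge1$ there is $z_0\in\Cu(B)$ such that
\[
4k\,\widehat{z_0}\le\widehat y+\widehat{\iota(u)},\qquad \widehat{y'}\le6k\,\widehat{z_0}+\widehat{\iota(u)}.
\]
\end{itemize}
\end{proposition}
\begin{proof}
(i) Let $x'\ll x$, and choose $x'\ll x''\ll x'''\ll t\ll x$. Choose $C$ with $\rho(t)\le Cu$, and put $L=4(3C+1)$ and $M=jL$. In $\Cu(Q_0)$ choose a chain
\[
\overline{x'''}=x_0\ll x_1\ll\dots\ll x_L\le\bar t,
\]
and put $z_i=x_i\wedge\bar y$. By Theorem \ref{thm: APRT}(i), $Mz_i$ is the infimum of the elements $(M-l)x_i+l\bar y$, for $0\le l\le M$. Since $jx_i\le j\bar y$, each of these dominates $(M-j)x_i$. So for $1\le i\le L$ there is $z_i'\ll z_i$ with $(M-j)x_{i-1}\le Mz_i'$. By Lemma \ref{lem: Cu}(i) there is $c_i$ with
\[
z_i'+c_i\le x_i\le z_i+c_i.
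\]
Let $c=c_1\wedge\dots\wedge c_L$. We have $x_0\le\bar y+c_i$ for every $i$, so $x_0\le\bar y+c$. If $\lambda$ is a functional with $\lambda(\bar t)<\infty$, then
\[
\lambda(c)\le\lambda(c_i)\le\lambda(x_i)-\lambda(x_{i-1})+\tfrac1L\lambda(\bar t).
\]
Summing over $i$ gives $L\lambda(c)\le2\lambda(\bar t)$, and this is also true when $\lambda(\bar t)=\infty$.

Choose $c'\ll c''\ll c$ with $\overline{x''}\le\bar y+c'$. By Lemma \ref{lem: Cu}(iii) there is $q\ge1$ with $qLc''\le3q\bar t$. Lemma \ref{lem: lift} gives $z_0$ and a $4$-small class $r$ such that
\[
x'\le y+z_0+r,\qquad qLz_0\le3qt+r.
\]
Applying $\rho$ to the second inequality, we see that the rank of $\rho(z_0)$ is at most $\frac{3C+1}{L}\widehat u=\frac14\widehat u$. Hence the rank of $\rho(z_0+r)$ is at most $\frac12\widehat u$. Since $A$ is pure, $\rho(z_0+r)\le u$, and so $z_0+r\le\iota(u)$ by \eqref{eq: iota-rho}. Thus $x'\le y+\iota(u)$ for every $x'\ll x$.

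(ii) Choose $y'\ll y''\ll y'''\ll y$. By Theorem \ref{thm: APRT}(ii) there is $z\in\Cu(Q_0)$ such that $5kz$ and $\bar y$ have the same rank. By Lemma \ref{lem: Cu}(iii), $p\,\overline{y'''}\le6kpz$ for some $p\ge1$. Choose $z'\ll z''\ll z$ with $p\,\overline{y''}\le6kpz'$. By the same lemma, $4kqz''\le q\bar y$ for some $q\ge1$. Lemma \ref{lem: lift} now gives $z_0$ and $r\le\iota(u)$ with $py'\le6kpz_0+r$ and $4kqz_0\le qy+r$. Passing to ranks finishes the proof.
\end{proof}

\section{Permanence properties}
We first use Proposition \ref{prop: sub} to remove the error term $\iota(u)$ for full elements.

\begin{proposition}\label{prop: full}
Let $A$ be as in Section 5, let $J$ be a direct summand of $B$, and let $y$ be a full element of $\Cu(J)$.
\begin{itemize}
\item[(i)] If $x\in\Cu(J)$ and $3\widehat x\le\widehat y$, then $x\le y$.
\item[(ii)] For all $y'\ll y$ and $k\ge1$ there is $z\in\Cu(J)$ with $kz\le y$ and $y'\le18kz$.
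\end{itemize}
\end{proposition}
\begin{proof}
By adding to $y$ a full element of the complementary summand, and projecting onto $J$ at the end, we may assume that $J=B$.

(i) Let $x'\ll x$. Since $\rho(x')\ll\rho(x)$, there is a compact set $K\subseteq\widehat A$ containing $\supp(\rho(x'))$. By Proposition \ref{prop: sub} there is $w$ with $K\subseteq\supp(w)$ and $\iota(w)\le y$. By almost divisibility and compactness there are $w_1\ll w_2$ with $2nw_2\le w$ and $K\subseteq\supp(w_1)$. Put $u=N(w_1)$. Then $\iota(u)\ll\iota(N(w_2))$ and $2\iota(N(w_2))\le y$. By Lemma \ref{lem: Cu}(ii) there is $c$ with
\[
\iota(u)+c\le y\le2c.
\]
Then $\widehat x\le\frac23\widehat c$, so $jx'\le jc$ for some $j\ge1$.

The ideal $I$ of $A$ generated by $u$ is $G$-invariant, and $\rho(x')\in\Cu(I)$. Hence $x'\in\Cu(I\rtimes_\alpha G)$, and $jx'\le jc_{I\rtimes_\alpha G}$. Apply Proposition \ref{prop: error}(i) to the algebra $I$, in which $u$ is full. We get $x'\le c+\iota(u)\le y$, and therefore $x\le y$.

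(ii) There is a full $u\in\Cu(A)$ with $24k\,\widehat{\iota(u)}\le\widehat y$. Indeed, choose $W_i\ll W_i'\ll W_i''$, for $i\ge1$, such that $\sum_iW_i$ is full, and choose $C_i\ge1$ with $\iota(W_i')\le C_iy$. By almost divisibility there is $w_i$ such that $24k2^iC_iw_i\le W_i'$ and $W_i$ is below a multiple of $w_i$. Take $u=\sum_iw_i$.

Let $z_0$ be given by Proposition \ref{prop: error}(ii), and put $z=z_0+\iota(u)$. Then $z$ is full, and
\[
k\widehat z\le\big(\tfrac14+\tfrac1{96}+\tfrac1{24}\big)\widehat y\le\tfrac13\widehat y,\qquad \widehat{y'}\le6k\widehat z.
\]
By (i), $kz\le y$ and $y'\le18kz$.
\end{proof}

\begin{theorem}\label{thm: main}
Let $A$ be a pure C*-algebra and let $\alpha\colon G\to\Aut(A)$ be an action of a finite group. Then $A\rtimes_\alpha G$ and $A^G$ are pure.
\end{theorem}
\begin{proof}
The algebra $A^G$ is isomorphic to a corner of $B=A\rtimes_\alpha G$, so it suffices to treat $B$. Pureness is separably inheritable, by the usual argument of adjoining witnesses to countably many Cuntz subequivalences (see \cite{PTV}). Hence $A$ is a directed union of separable, pure, $G$-invariant subalgebras. We may therefore assume that $A$ is separable and, after tensoring with $\K$, that it is as in Section 5. The same is then true of all its invariant subquotients.

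Let $J$ be an ideal of $B$, and let $0=J_0\subseteq\dots\subseteq J_n=J$ be given by Proposition \ref{prop: strata}. Proposition \ref{prop: full} applies to each quotient $J_l/J_{l-1}$. We prove the following by induction on $l$, along the lines of the extension argument of \cite{PTV}.
\begin{itemize}
\item[(a)] If $x\in\Cu(J_l)$, and $y_1,\dots,y_{3l}$ are full in $\Cu(J_l)$ with $x<_sy_i$ for all $i$, then $x\le\sum_iy_i$.
\item[(b)] If $y$ is full in $\Cu(J_l)$, $y'\ll y$, and $k\ge1$, then there is $z$ with $kz\le y$ and $y'\le18\cdot2^lkz$.
\end{itemize}
Both are trivial for $l=0$. Let $l\ge1$, and write $J'=J_{l-1}$ and $\omega=\omega_{J'}$.

(a) By Proposition \ref{prop: full}(i) we have $x\le y_1+y_2+y_3+\omega$. Let $x'\ll x$. By Lemma \ref{lem: Cu}(iv),
\[
x'\le y_1+y_2+y_3+x_{J'}.
\]
Now $x_{J'}<_s(y_i)_{J'}$, and these elements are full in $\Cu(J')$. So $x_{J'}\le y_4+\dots+y_{3l}$ by induction, and (a) follows.

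(b) Choose $y'\ll y_1\ll y_2\ll y_3\ll y$. Apply Proposition \ref{prop: full}(ii) in $J_l/J'$ to the images of $y_3\ll y$, with $2k$ in place of $k$, and lift the result by Lemma \ref{lem: Cu}(v). This gives $z_1$ with
\[
2kz_1\le y,\qquad y_2\le36kz_1+\omega.
\]
Choose $z_2\ll z_1$ with $y_1\le36kz_2+\omega$. By Lemma \ref{lem: Cu}(ii) there is $c$ with $kz_2+c\le y\le2c$. In particular $c_{J'}$ is full in $\Cu(J')$. By Lemma \ref{lem: Cu}(iv) we have $y'\le36kz_2+t$, where $t\ll(y_1)_{J'}\le2c_{J'}$. Thus $t\le2c'$ for some $c'\ll c_{J'}$. By induction there is $z_3$ with $kz_3\le c_{J'}$ and $c'\le18\cdot2^{l-1}kz_3$. The element $z=z_2+z_3$ satisfies (b).

We can now verify the hypotheses of Theorem \ref{thm: APTV} for $B$. Suppose that $x<_sy_i$ for $1\le i\le3n$, and let $J$ be the ideal generated by $x$. Then $x<_s(y_i)_J$, and $(y_i)_J$ is full in $\Cu(J)$. So $x\le\sum_iy_i$ by (a). Given $y'\ll y$ and $k$, apply (b) to the ideal generated by $y$. Thus Theorem \ref{thm: APTV} applies with $m=3n$ and $C=18\cdot2^n$, and $B$ is pure.
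\end{proof}

\begin{corollary}\label{cor: graded}
The following statements hold.
\begin{itemize}
\item[(i)] Crossed products of pure C*-algebras by locally finite groups are pure.
\item[(ii)] Let $C=\bigoplus_{g\in G}C_g$ be a C*-algebra graded by a finite group. If $C_e$ is pure, then so is $C$. In particular, twisted and partial crossed products of pure C*-algebras by finite groups are pure.
\item[(iii)] Let $\Lambda$ be a normal subgroup of finite index in a discrete group $\Gamma$. If $\mathrm C^*_r(\Lambda)$ is pure, then so is $\mathrm C^*_r(\Gamma)$.
\item[(iv)] Let $G$ be finite and solvable. Then $A$ is pure if and only if $A\rtimes_\alpha G$ is pure.
\end{itemize}
\end{corollary}
\begin{proof}
(i) Such a crossed product is the inductive limit of the crossed products by the finite subgroups.

(ii) Let $A\subseteq\M_n(C)$ consist of the matrices $(c_{g,h})$ with $c_{g,h}\in C_{g^{-1}h}$. Its diagonal corners are isomorphic to $C_e$. They generate pure ideals whose sum is $A$, so $A$ is pure. The group acts on $A$ by left translation of the indices, and the fixed point algebra is isomorphic to $C$.

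(iii) Apply (ii) to the grading by $\Gamma/\Lambda$.

(iv) If $H$ is normal in $G$ with abelian quotient, then $A\rtimes_\alpha H$ is the fixed point algebra of the dual action of $\widehat{G/H}$ on $A\rtimes_\alpha G$. Now use Theorem \ref{thm: main} along the derived series.
\end{proof}

Recall that $A$ is purely infinite if and only if $2x=x$ for all $x\in\Cu(A)$ (\cite{Kirchberg-Rordam}). Such an algebra is pure. So the Rokhlin property can also be dropped from the corresponding statement in \cite{Santiago}.

\begin{corollary}
If $A$ is purely infinite and $G$ is finite, then $A\rtimes_\alpha G$ and $A^G$ are purely infinite.
\end{corollary}
\begin{proof}
By Theorem \ref{thm: main} and Lemma \ref{lem: Cu}(iii), it suffices to show that every functional $\lambda$ on $\Cu(B)$ takes only the values $0$ and $\infty$. Suppose that $\lambda(x)<\infty$. Let $J$ be the ideal generated by $x$, and let $(J_l)_l$ be as in Proposition \ref{prop: strata}. Assume that $\lambda$ vanishes on $\Cu(J_{l-1})$. Then it induces a functional on $\Cu(J_l/J_{l-1})$, which we extend by zero to a functional $\mu$ on $\Cu((I_l/I_{l-1})\rtimes_\alpha G)$. If $w'\ll w$ in $\Cu(I_l/I_{l-1})$, then $\mu(\iota(w'))$ is finite, and it is zero because $2w'=w'$. Thus $\mu\circ\iota=0$, and $\mu=0$ by \eqref{eq: iota-rho}. By induction on $l$ we get $\lambda(x)=0$.
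\end{proof}

\end{document}
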